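\documentclass[12pt,a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dimh}{dim_H}

\begin{document}

\title{Visible parts of continua and Ahlfors regular sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ be a compact planar set of Hausdorff dimension $s\ge1$ which is
connected or Ahlfors regular. We prove that the visible parts of $E$ from almost
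all lines and almost all points have dimension at most $(s+1)/2$. This improves
the estimates of O'Neil for continua and those of D\k{a}browski and of Li and
Taylor for regular sets. For $1\le s\le6/5$ the exponent $(s+1)/2$ is the best
possible in both classes: it is attained by a Jordan curve, and approached by
Ahlfors regular Jordan curves, from all lines simultaneously.
\end{abstract}

\maketitle

\section{Introduction, notation and results}

\subsection{Visible parts}

An observer placed at a point, or along a line, sees those points of a set that
are not hidden behind other points of the set.

\begin{definition}
Let $E\subset\R^2$ be compact. For a point $p\notin E$ and a line $\ell$
disjoint from $E$, the \textbf{visible parts} of $E$ from $p$ and from $\ell$ are
\[
V_p(E)=\{z\in E:[z,p]\cap E=\{z\}\},\quad
V_\ell(E)=\{z\in E:[z,z_\ell]\cap E=\{z\}\},
\]
where $z_\ell$ is the point of $\ell$ nearest to $z$.
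\end{definition}

If $\dimh E\le1$, almost all visible parts have the same Hausdorff dimension as
$E$, and if $\dimh E>1$ they have dimension at least $1$ \cite{JJMO}. It was
long expected that in the second case the typical dimension is exactly $1$, see
\cite[Problem 11]{M2}. This is true for quasi-circles and graphs of continuous
functions \cite{JJMO}, for fractal percolation \cite{AJJRS}, and for several
classes of self-similar and self-affine sets \cite{FF,JJSW,R}.

For arbitrary compact sets the problem has now been solved. The almost sure
upper bound $1.99$ of T. Orponen \cite{O1} was lowered to $\frac{11}6$ by
D. D\k{a}browski \cite{D} and to $\frac32$ by T. Orponen and A. Rutar \cite{OR}.
Orponen \cite{O2} then constructed a compact set whose visible parts have
dimension at least $\frac32$ in all directions.

\subsection{Continua and Ahlfors regular sets}

The set in \cite{O2} is neither connected nor regular, and Problem 1 of that
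paper asks whether typical visible parts are at most $1$-dimensional under one
of these two assumptions. Recall that a compact set $E$ is
\textbf{Ahlfors $s$-regular} if it carries a measure $\nu$ such that, for some
$C\ge1$,
\begin{equation}\label{regular}
C^{-1}r^s\le\nu(D(z,r))\le Cr^s\quad\text{for all }z\in E\text{ and }0<r\le1.
\end{equation}
Here $D(z,r)$ is the open disc with centre $z$ and radius $r$.

In both classes there are estimates in terms of $s=\dimh E>1$. For a continuum,
T. C. O'Neil \cite{ON} proved that
\begin{equation}\label{oneil}
\dimh V_p(E)\le\frac12+\sqrt{s-\frac34}
\end{equation}
for almost all $p\notin E$. For a regular set, D\k{a}browski \cite{D} obtained
the bound
\begin{equation}\label{dabrowski}
\dimh V_\ell(E)\le s-\alpha(s-1)
\end{equation}
in almost all directions with $\alpha=1/(3+\sqrt6)$. Z. Li and K. Taylor
\cite{LT} raised the coefficient to $\alpha=1/(3+\sqrt{8-2s})$, which is at most
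$\frac15$. We show that the two problems are governed by the same exponent, and
that this exponent is optimal on an interval of dimensions.

\subsection{Statement of results}

Below, ``almost all lines'' means all lines whose direction lies outside a set
of measure zero.

\begin{theorem}\label{upper}
Let $E\subset\R^2$ be a compact set with $s=\dimh E\ge1$. If $E$ is connected or
Ahlfors regular, then
\[
\dimh V_\ell(E)\le\frac{s+1}2\quad\text{and}\quad\dimh V_p(E)\le\frac{s+1}2
\]
for almost all lines $\ell$ disjoint from $E$ and for Lebesgue almost all
$p\notin E$. If $E$ is connected and $\frac{s+1}2<t\le s$, the directions of the
lines $\ell$ with $\dimh V_\ell(E)>t$ form a set of dimension at most
$\frac{s-t}{t-1}$.
\end{theorem}

This is strictly stronger than \eqref{oneil} for every $s\in(1,2]$, and it gives
\eqref{dabrowski} with $\alpha=\frac12$. Our second theorem shows that the bound
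cannot be improved when $s\le\frac65$.

\begin{theorem}\label{sharp}
In each of the following cases there is a Jordan curve $\Gamma$ in the closed
unit disc such that
\[
\dimh V_\ell(\Gamma)\ge t\quad\text{and}\quad\dimh V_p(\Gamma)\ge t
\]
for every line $\ell$ disjoint from $\Gamma$ and every point $p$ with $|p|\ge2$.
\begin{enumerate}
\item[(i)] Here $1<s\le\frac65$ and $t=\frac{s+1}2$, and the curve satisfies
$\dimh\Gamma=s$.
\item[(ii)] Here $1<s<2$ and $t<\min\{\frac{s+1}2,\frac{11}{10}\}$, and the curve
is Ahlfors $s$-regular.
\end{enumerate}
\end{theorem}

Thus, for $1\le s\le\frac65$, the smallest almost sure upper bound for the
dimension of visible parts is exactly $\frac{s+1}2$, both among continua of
dimension $s$ and among $s$-regular sets. In particular, both parts of
\cite[Problem 1]{O2} have a negative answer.

\begin{remark}
The number $\frac65$ comes from inequality \eqref{chernoff} and has not been
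optimized. We do not determine the optimal bound for $s>\frac65$.
\end{remark}

The exponent has a simple explanation for continua. At scale $\delta$, a visible
part of dimension $t$ lies mostly on spikes whose ratio of width to length is
about $\delta^{t-1}$ or less. Spikes pointing in different directions cannot
overlap. Hence $E$ contains about $\delta^{-(t-1)}$ essentially disjoint visible
parts, and $s\ge2t-1$. For equality one needs a curve on which a large
proportion of all lines end inside narrow inlets. We obtain it by a carving
procedure that loses no lines at all.

Some ingredients have earlier sources. Using connectedness to restrict the lines
of sight from two viewpoints goes back to \cite{ON}. Our argument for regular
sets starts, as do \cite{O1,D}, from $L^2$ estimates for projections of
localized measures. The carving is a relative of the classical Venetian blind
construction. Self-affine iteration of a finite configuration of points and
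lines was used by A. Logunov and D. Zakharov \cite{LZ} in the minimal distance
problem, and complete residue systems are a standard device in the theory of
self-affine tiles \cite{B}.

\subsection{Notation and organization}

We write $a=O(b)$, or $b=\Omega(a)$, if $a\le Cb$ for a constant $C$. The first
coordinate of $z\in\R^2$ is $x(z)$. For a slope $\theta\in\R$ and a closed set
$E$, put $\pi_\theta(x,y)=y-\theta x$ and
\[
R_\theta(z)=\{z+(x,\theta x):x>0\},\qquad
V^\theta(E)=\{z\in E:R_\theta(z)\cap E=\emptyset\}.
\]
Sets of lines $y=\theta x+b$ are measured by $d\theta\,db$. For a word
$w=w_1\dots w_k$ and maps $f_a$, we write $|w|=k$ and
$f_w=f_{w_1}\circ\dots\circ f_{w_k}$.

Section~\ref{lemmas} contains the geometric lemmas. Only the first two are
needed for Theorem~\ref{upper}. The statements on lines are proved in
Section~\ref{lines} and those on points in Section~\ref{points}.

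\section{Technical lemmas}\label{lemmas}

\subsection{Enclosed points}

We say that a closed set $E$ has the \textbf{sector property} if the following
holds. Whenever $-1\le\theta<\theta'\le1$, $a\in V^\theta(E)$,
$a'\in V^{\theta'}(E)$, and the rays $R_\theta(a)$ and $R_{\theta'}(a')$ meet at
a point $c$, the open sector between $R_\theta(c)$ and $R_{\theta'}(c)$ is
disjoint from $E$. Every continuum has this property, since it misses the
boundary of the sector and contains the point $a$, which is outside the sector.

Fix $\eps,\delta\in(0,1)$ and $\varphi\in(0,1]$. Let
$L=\lceil\delta^{-\eps}\rceil$ and let $k\le1/\eps$ be the largest integer with
$L^k\le1/\delta$. For $|\theta|\le1$, a point $z\in V^\theta(E)$ is
\textbf{$W$-enclosed} for $\theta$ if there are $a_+,a_-\in V^\theta(E)$ with
\[
3\delta\le\pm\bigl(\pi_\theta(a_\pm)-\pi_\theta(z)\bigr)\le W\delta
\quad\text{and}\quad x(a_\pm)\le x(z)-W\delta/\varphi .
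\]
It is \textbf{enclosed} if this holds for some $W\in\{L,L^2,\dots,L^k\}$.

\begin{lemma}\label{angles}
Let $E$ have the sector property and let $Q$ be a square of side $\delta$ with
sides parallel to the axes. The slopes $\theta\in[-1,1]$ for which $Q$ contains
an enclosed point can be covered by at most $1/\eps$ intervals of length
$5\varphi$.
\end{lemma}

\begin{proof}
Let $z,z'\in Q$ be $W$-enclosed for $\theta$ and $\theta'$ respectively, with
witnesses $a_\pm$ and $a'_\pm$. Note that $W\ge3$. It suffices to exclude
$\theta'-\theta>5\varphi$.

The ray $R_\theta(a_-)$ passes below $z$ at a vertical distance in
$[3\delta,W\delta]$. Since $|\pi_{\theta'}(z)-\pi_{\theta'}(z')|\le2\delta$, the
ray $R_{\theta'}(a'_+)$ passes above $z$ at a vertical distance in
$[\delta,(W+2)\delta]$. If $\theta'-\theta>5\varphi$, the lines containing these
rays cross to the left of $z$, at horizontal distance less than
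$3W\delta/(5\varphi)$. Both rays start at least
$W\delta/\varphi-\delta\ge2W\delta/(3\varphi)$ to the left of $z$. So the rays
meet and $z$ lies in the sector between them, a contradiction.
\end{proof}

\begin{lemma}\label{covering}
Let $E$ be closed and $|\theta|\le1$. The points of $V^\theta(E)$ in a given unit
square that are not enclosed can be covered by $O(\delta^{-1-\eps}/\varphi)$
squares of side $\delta$. The implicit constant depends only on $\eps$.
\end{lemma}

\begin{proof}
Let $A$ be the set of these points in the coordinates $u=\varphi x/\delta$,
$v=\pi_\theta/\delta$. It lies in a square of side $O(1/\delta)$. Let $n(W)$ be
the number of cells of the half-open $W\times W$ grid that meet $A$. A unit cell
corresponds to a parallelogram that can be covered by $O(1/\varphi)$ squares of
side $\delta$. So we have to show that $n(1)=O(L/\delta)$.

Let $W=L^j$ with $0\le j<k$. Consider a strip $iLW\le v<(i+1)LW$, divided into
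$L$ substrips of width $W$, and let $n'$ be the number of $LW$-cells of the strip
that meet $A$. No point of $A$ is $LW$-enclosed. Hence the part of $A$ in the
strip is a union $A^+\cup A^-$ such that, for $z\in A^\pm$ and every $a\in A$ in
the strip,
\[
\pm(v(a)-v(z))\ge3\quad\text{implies}\quad u(a)>u(z)-LW .
\]

We count the $W$-cells meeting $A^+$. In each substrip that meets $A^+$, let
$u^*$ be the supremum of $u$ over the points of $A^+$ in it, and discard the at
most $L+1$ cells that meet $\{u^*-LW\le u\le u^*\}$. The remaining cells of this
substrip lie in $\{u<u^*-LW\}$. On the other hand, all points of $A$ in the
substrips whose index is larger by at least $4$ satisfy $u\ge u^*-LW$. Therefore
each $u$-interval of the $W$-grid carries at most $4$ remaining cells of the
strip. At most $Ln'$ such intervals are occupied, so $A^+$ meets at most
$4Ln'+L(L+1)$ cells. The same is true of $A^-$.

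Summing over the $O(1/(\delta LW))$ strips that meet $A$, we find that
$c(W)=\delta Wn(W)$ satisfies
\[
c(W)\le8c(LW)+O(L).
\]
Trivially $c(L^k)=O(1/(\delta L^k))=O(L)$. Thus $c(1)=O(8^{1/\eps}L)$.
\end{proof}

\subsection{Carving}

We turn to the construction. In this subsection implicit constants are absolute.
For a closed set $S$ and $z\in\partial S$, let
\[
I(z)=\{\theta\in(0,1):R_\theta(z)\cap S=\emptyset\}.
\]
The next lemma gives a polygon on which many lines end at points that see only a
narrow range of directions. It is essential that the flat pieces around these
points are only polynomially small.

\begin{lemma}\label{carving}
For arbitrarily large integers $M$, writing $\mu=1/M$, there are a closed set
$S\subset\{x\le0\}$ and a Borel set $G\subset\partial S$ with the following
properties. The boundary $\partial S$ is a simple polygonal curve that coincides
with the $y$-axis outside $[-2,0]\times[-1,1]$, and:
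\begin{enumerate}
\item The lines passing through a point $z\in G$ with a slope in $I(z)$ form a set
of measure $\Omega(1/\log M)$.
\item For $z\in G$, the set $I(z)$ is an interval and $8\mu\le|I(z)|<16\mu$.
\item Each edge that meets $G$ has a finite slope $\sigma$ and an associated
number $m\ge8\mu$ such that, for each $z\in G$ on this edge,
$0<|\theta-\sigma|\le m$ for all $\theta\in I(z)$. Moreover, the parallelogram
\[
\Pi(z)=\{z+(x,\sigma x+y):|x|\le m^8/10,\ |y|\le m^9/10\}
\]
lies in $[-2,0]\times[-1,1]$ and is cut by the edge into two halves, one of which
is $S\cap\Pi(z)$. Such halves belonging to different edges are disjoint.
\end{enumerate}
\end{lemma}

\begin{proof}
We work with the line $x=1$ in place of the $y$-axis and translate at the end.
Let $e=[0,1]\times\{0\}$. Let $T$ and $T^+$ be the closed triangles with base $e$
and third vertex $(-1,-\frac12)$ and $(\frac12,\frac14)$, respectively. The
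\textbf{notch} $\Delta$ is the triangle with vertices $(0,0)$, $(\frac15,0)$ and
$q=(-\frac15,-\frac2{15})$. Define
\begin{align*}
g_1(x,y)&=q+\tfrac15\bigl(x,\tfrac23x-\tfrac23y\bigr),\\
g_2(x,y)&=q+\tfrac25\bigl(x,\tfrac13x+\tfrac23y\bigr),\\
g_3(x,y)&=(\tfrac15,0)+\tfrac45(x,y).
\end{align*}
Then $g_1(e)$ and $g_2(e)$ are the sides of $\Delta$ with slopes $\frac23$ and
$\frac13$, and $g_3(e)$ is the part of $e$ to the right of $\Delta$.

The third vertex of $g_1(T)$ is $(-\frac25,-\frac15)$, and that of both $g_2(T)$
and $g_3(T)$ is $(-\frac35,-\frac25)$. These two points lie on the two slanted
sides of $T$. Together with $(0,0)$ and $(\frac15,0)$ they span a convex
quadrilateral that contains $q$ in its interior. Consequently $\Delta$, $g_1(T)$,
$g_2(T)$ and $g_3(T)$ lie in $T$ and have disjoint interiors. Also
$g_1(T^+)\subset g_2(T^+)=\Delta$ and $g_3(T^+)\subset T^+$.

Let $S_0$ be the closure of $\{x\le1\}$ minus the triangle with vertices $(0,0)$,
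$(1,0)$, $(1,1)$. Let $S_{N+1}$ be the closure of
$S_N\setminus\bigcup_{|w|=N}g_w(\Delta)$. By induction, $\partial S_N$ is the
simple polygonal curve obtained from $\partial S_0$ by replacing $e$ with the
edges $g_w(e)$, $|w|=N$. Moreover, the triangles $g_w(T)$ lie in $S_N$ and have
disjoint interiors, and the interiors of the triangles $g_w(T^+)$ do not meet
$S_N$.

The linear part of $g_w$ has the form $(x,y)\mapsto h_w(x,\sigma_wx\pm m_wy)$.
The numbers $h_w$ and $m_w$ are multiplicative in $w$, with
\[
(h_1,h_2,h_3)=(\tfrac15,\tfrac25,\tfrac45),\qquad
(m_1,m_2,m_3)=(\tfrac23,\tfrac23,1).
\]
The map $g_w$ multiplies the measure of sets of lines by $h_wm_w^2$. Let $\LL$ be
the set of lines that meet $e$ and have slope in $(0,1)$. Its measure is
$\frac12$.

\smallskip
\noindent\textbf{Claim.} Take a line with slope in $(0,1)$ that avoids the
vertices of $\partial S_N$, and let $z_N$ be its rightmost point in $S_N$. The
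point $z_N$ lies on one of the edges $g_w(e)$, $|w|=N$, if and only if the line
belongs to $\LL$. If $z_N\in g_w(e)$, then the line belongs to $g_w(\LL)$.
\smallskip

This is clear for $N=0$. In passing from $N$ to $N+1$, the rightmost point
changes only if $z_N$ lies on the base of a notch $g_w(\Delta)$. Then $z_{N+1}$
is the point where the line leaves that notch. After applying $g_w^{-1}$, we have
a line with slope in $(0,1)$ that enters $\Delta$ through its horizontal side. If
it leaves through $g_1(e)$, its slope is less than $\frac23$. If it leaves
through $g_2(e)$, its slope is greater than $\frac13$. Since $g_1$ and $g_2$ map
the slopes in $(0,1)$ onto $(0,\frac23)$ and $(\frac13,1)$, the claim follows.

Now let $S=S_N$ with $N$ large, and let $z$ be an interior point of an edge
$g_w(e)$. Two rays with slopes in $I(z)$ bound a sector. Each of the two
components of $\partial S\setminus\{z\}$ misses these rays and has points outside
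the sector, so the open sector is disjoint from $S$. Hence $I(z)$ is an interval.
By the claim, it lies in an interval of length $m_w$ with endpoint $\sigma_w$.

Call $z=g_w(u,0)$ \textbf{good} if
\begin{equation}\label{good}
h_w\min\{u,1-u\}\ge m_w^8\quad\text{and}\quad|I(z)|\ge2^{-N}.
\end{equation}
By the claim, the lines of $\LL$ for which $z_N$ fails the first condition have
measure at most
\begin{equation}\label{chernoff}
\sum_{|w|=N}h_wm_w^2\min\Bigl\{\frac12,\frac{m_w^8}{h_w}\Bigr\}
\le\sum_{|w|=N}h_w^{1/2}m_w^6
=\Bigl(\frac{1+\sqrt2}{\sqrt5}\Bigl(\frac23\Bigr)^6+\frac2{\sqrt5}\Bigr)^N
<0.99^N .
\end{equation}
For lines through an edge of slope $\sigma$, the measure $d\theta\,db$ equals
$|\theta-\sigma|\,d\theta\,dx$, where $x$ is the first coordinate of the point of
intersection. So the lines for which $z_N$ fails the second condition have
measure at most $2^{-N}\sum_wh_wm_w=(\frac35)^N$. Thus $z_N$ is good for a set of
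lines of measure at least $\frac14$.

A good point satisfies
\[
2^{-N}\le|I(z)|\le m_w\le h_w^{1/8}\le(\tfrac45)^{N/8}.
\]
By the pigeonhole principle there is a power of two $M=1/\mu$, with $\log M$
comparable to $N$, such that the set $G$ of good points with
$8\mu\le|I(z)|<16\mu$ satisfies (1). Finally, put $\sigma=\sigma_w$ and $m=m_w$.
By \eqref{good}, $g_w^{-1}(\Pi(z))$ is a square centred at $(u,0)$ with half side
at most $\frac1{10}\min\{u,1-u\}$. This square lies in the interior of
$T\cup T^+$, which gives (3).
\end{proof}

We next convert this polygon into a piece that can be iterated. Let
\[
U=[-1,0]\times[-1,1],\quad U^+=[-2,1]\times[-2,2],\quad
B=\{x\ge-2,\ |y|\le6+2x\}.
\]
Note that $U\subset U^+\subset B$ and that $B$ is convex.

\begin{definition}
Let $M,\Lambda,K\ge3$ be integers and put $\mu=1/M$, $\lambda=1/\Lambda$ and
$\rho=\lambda\mu$. A \textbf{pattern} with these parameters consists of a simple
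polygonal curve $\gamma$, equal to the $y$-axis outside $U$, and of maps
\[
f_a(x,y)=(x_i+\lambda x,\ y_a+\lambda j\mu x+\rho y),\qquad
a=(i,j),\ 1\le i\le K\Lambda,\ |j|\le M,
\]
where $i$ and $j$ are integers, such that:
\begin{enumerate}
\item[(P1)] $f_a(U^+)\subset U$, and $f_a(B)\cap f_b(U^+)=\emptyset$ for $a\ne b$.
\item[(P2)] $\gamma\cap f_a(B)=f_a(\{0\}\times[-6,6])$.
\item[(P3)] The numbers $\Lambda^2x_i$ are integers, and each residue class
modulo $\Lambda$ occurs for exactly $K$ indices $i$.
\item[(P4)] The curve $\gamma$ meets the line $x=-1$, and it has no
\textbf{sharp} vertex, that is, no vertex from which both edges go strictly to
the left or both go strictly to the right.
\end{enumerate}
\end{definition}

\begin{lemma}\label{pattern}
There is $c>0$ such that, for arbitrarily large $M$ and every integer
$\Lambda\ge10^4M^9$, a pattern with $K=\lfloor cM/\log M\rfloor$ exists.
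\end{lemma}

\begin{proof}
Take $M$, $S$ and $G$ from Lemma~\ref{carving}. Put $d=\mu^8$, $\tau=\mu/100$ and
$\lambda'=\lambda/\tau$, so that $\lambda'\le d/100$.

\smallskip
\noindent\textbf{Step 1: centres.} On each edge choose a maximal subset of $G$
whose first coordinates are $10d$-separated, and call its points
\textbf{centres}. For a centre $z$, choose $\theta=\theta_z\in\mu\Z$ within
$\mu/2$ of the midpoint of $I(z)$. With $\sigma=\sigma_z$ and $m$ as in
Lemma~\ref{carving}(3), we have
\[
[\theta-3\mu,\theta+3\mu]\subset I(z)\quad\text{and}\quad
3\mu\le|\theta-\sigma|\le m .
\]
Let $\Pi'(z)=\{z+(x,\sigma x+y):|x|\le10d,\ |y|\le10dm\}$, a subset of $\Pi(z)$.
We claim that
\begin{equation}\label{cone}
S\cap R_\vartheta(z')\subset\Pi(z)\quad\text{if }z'\in\Pi'(z)\text{ and }
|\vartheta-\theta|\le2\mu .
\end{equation}
Indeed, a point of this ray has the form $z+(x,\theta x+y)$ with $x\ge-10d$ and
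$|y|\le23dm+2\mu x$. If $x>23dm/\mu$, it lies on a ray from $z$ with slope in
$I(z)$, and so outside $S$. Otherwise $|x|\le23\mu^7m$ and
$|(\theta-\sigma)x+y|\le23\mu^7m^2+69\mu^8m$. As $\mu\le m/8$, the point is then
in $\Pi(z)$.

Let $z'\in G$ lie on the same edge as $z$, with $|x(z')-x(z)|\le10d$. By
\eqref{cone} we have $\theta\in I(z')$, so
$I(z')\subset[\theta-16\mu,\theta+16\mu]$. The lines through such points $z'$
with slopes in $I(z')$ therefore have measure $O(d\mu|\theta-\sigma|)$. Summing
over the centres and using Lemma~\ref{carving}(1), we obtain
\begin{equation}\label{width}
\sum_zd\,|\theta_z-\sigma_z|=\Omega(M/\log M).
\end{equation}

\smallskip
\noindent\textbf{Step 2: slots.} Near a centre $z$ use the coordinates $(X,Y)$
of the point $z+\lambda'(X,\theta X+\mu Y)$. Within $\Pi(z)$, the set $S$ is the
half-plane $X\le Y/\beta$, where $\beta=(\sigma-\theta)/\mu$ and $|\beta|\ge3$.
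Call each $Y_0\in200\Z$ with $|Y_0|\le|\beta|d/\lambda'$ a \textbf{position} at
$z$. There are at least $d|\theta-\sigma|/(200\lambda'\mu)$ of them. By
\eqref{width}, the total number of positions is $\Omega(\Lambda M/\log M)$. We
keep exactly $K\Lambda$ of them and index them by $i$.

For the $i$th position choose $X_0$ with $Y_0/\beta-X_0\in[10,11]$, and define
\[
\widetilde f_i(X,Y)=z+\lambda'\bigl(X_0+X,\ \theta(X_0+X)+\mu(Y_0+Y)\bigr).
\]
As $X_0$ varies, the number $x_i=\tau\,x(\widetilde f_i(0,0))$ runs through a
closed interval of length $\lambda$. We may therefore choose $\Lambda^2x_i$ to be
an integer in any prescribed residue class modulo $\Lambda$, and we do this so
that (P3) holds.

Let $B^+=\{X\ge-2,\ |Y|\le7+2X\}$. The set $\widetilde f_i([-100,100]^2)$ lies in
$\Pi'(z)$, within horizontal distance $3d$ of $z$. Since $B^+$ is contained in
the cone with apex $(-\frac72,0)$ and slopes in $[-2,2]$, \eqref{cone} shows that
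$Z_i=S\cap\widetilde f_i(B^+)$ lies in $\Pi(z)$. The points of $B^+$ with
$X\le11+|Y|/3$ satisfy $|Y|\le87$ and $X\le40$. Hence
\[
\widetilde f_i(U^+)\subset Z_i\subset\widetilde f_i([-2,40]\times[-87,87]).
\]
It follows that the sets $Z_i$ are pairwise disjoint, whether they belong to the
same centre, to different centres on one edge, or to different edges.

Remove from $S$ the slots $\widetilde f_i(B^+\cap\{X\ge0\})$. The boundary of the
resulting set is a simple polygonal curve $\widetilde\gamma$, and
\[
\widetilde\gamma\cap\widetilde f_i(B)=\widetilde f_i(\{0\}\times[-6,6]),\qquad
\widetilde f_i(B)\cap\widetilde f_{i'}(U^+)=\emptyset\quad(i\ne i').
\]
The rectangle $P=[-2,0]\times[-3,3]$ contains the part of $\widetilde\gamma$ off
the $y$-axis. It also contains all the sets $\widetilde f_i(B)\cap\{x\le0\}$,
because the slopes $\theta\pm2\mu$ belong to $(0,1)$.

\smallskip
\noindent\textbf{Step 3: sheared copies.} For integers $k$ with $|k|\le2M$, let
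\[
H_k(x,y)=\tau(x,\ y+k\mu x+20k).
\]
The sets $H_k(P)$ are pairwise disjoint and lie in
$[-1,0]\times[-\frac12,\frac12]$. Form $\gamma$ from the $y$-axis by replacing
$H_k(\{0\}\times[-3,3])$ with $H_k(\widetilde\gamma\cap P)$ for each $k$. If the
$i$th position has the slope $\theta=j_i\mu$, put
$f_{(i,j)}=H_{j-j_i}\circ\widetilde f_i$ for $|j|\le M$. These maps have the
required form, and (P1)--(P3) hold.

To obtain (P4), first replace $\{0\}\times[0.7,0.8]$ by the other three sides of
the rectangle $[-1,0]\times[0.7,0.8]$. Then cut off each sharp vertex by a very
short vertical edge. This does not affect (P2), because the sharp vertices lie
outside the closed set $\bigcup_af_a(B)$.
\end{proof}

\subsection{Iteration}

Fix a pattern. In this subsection implicit constants may depend on it. For
$|w|=k$ we have
\begin{equation}\label{composition}
f_w(x,y)=(x_w+\lambda^kx,\ y_w+\lambda^k\theta_wx+\rho^ky),\qquad|\theta_w|\le2 .
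\end{equation}
Thus $f_w$ multiplies distances by at least $\rho^k/3$, and $f_w(U^+)$ contains
the $\rho^k/3$-neighbourhood of $f_w(U)$. By (P1), the sets $f_w(U^+)$ with
$|w|=k$ are pairwise disjoint. Also $f_a(B)\subset B$, since $f_a(B)$ is a union
of rays that start in $U$ and have slopes in $[-2,2]$.

Start from the $y$-axis, and at step $k=0,1,\dots$ replace the segment
$f_w(\{0\}\times[-1,1])$ by the arc $f_w(\gamma\cap U)$ for each $w$ with
$|w|=k$. The changes take place in disjoint nested sets whose diameters tend to
zero, so the curves converge to a simple curve $\Gamma_0$. It contains the
attractor $F$ of the maps $f_a$, and it agrees with $\gamma$ outside
$\bigcup_af_a(U)$. From (P1) and (P2) we get
$\Gamma_0\cap f_a(B)=f_a(\Gamma_0\cap B)$, and by induction
\begin{equation}\label{selfaffine}
\Gamma_0\cap f_w(B)=f_w(\Gamma_0\cap B)\subset f_w([-1,0]\times[-6,6]).
\end{equation}

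For a point $z$ on a curve $\Gamma$, let $\kappa(z)$ be the supremum of the radii
$r$ such that $\Gamma\cap D(z,r)$ is a diameter of $D(z,r)$, or $0$ if there is
no such radius. The function $\kappa$ is $1$-Lipschitz on $\Gamma$. On $\Gamma_0$
it vanishes at the points of $F$. Put $\bar K=(2M+1)K$ and
\begin{equation}\label{exponents}
s_0=1+\frac{\log\bar K}{\log(1/\rho)},\qquad t_0=1+\frac{\log K}{\log(1/\rho)}.
\end{equation}

\begin{lemma}\label{iteration}
The curve $\Gamma=\Gamma_0$ has the following properties.
\begin{enumerate}
\item[(a)] For $0<r\le R\le1$, the part of $\Gamma$ in any disc of radius $R$ can
be covered by $O((R/r)^{s_0})$ discs of radius $r$.
\item[(b)] For $z\in\Gamma$ and $0<r\le1$, there is $z'\in\Gamma\cap D(z,r)$ with
$\kappa(z')=\Omega(r)$.
\item[(c)] We have $\dimh(F\cap V^\theta(\Gamma))\ge t_0$ for all $|\theta|\le1$.
Likewise, for each $p$ in $\Sigma=\{x\ge4M,\ |y|\le x\}$, the points $z\in F$
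with $[z,p]\cap\Gamma=\{z\}$ form a set of dimension at least $t_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We begin with a counting observation. If $v=(i_1,j_1)\dots(i_l,j_l)$, then
\[
\Lambda^{l+1}x_v=\sum_{n=1}^l\Lambda^{l-n}\cdot\Lambda^2x_{i_n}\in\Z .
\]
By (P3), this integer leaves at most $K$ choices for $i_l$, then at most $K$ for
$i_{l-1}$, and so on. Now fix $w$ and a disc of radius $R$. If $f_{wv}(U^+)$
meets the disc, then $x_{wv}=x_w+\lambda^{|w|}x_v$ lies in a fixed interval of
length $O(R+\lambda^{|w|+l})$. Hence such words $v$ of length $l$ involve at most
\begin{equation}\label{count}
O\bigl(K^l(1+R\lambda^{-|w|-l})\bigr)
\end{equation}
different sequences $(i_1,\dots,i_l)$. The number of the words themselves obeys
the same bound with $\bar K$ in place of $K$.

\smallskip
(a) We may take $R=\rho^n$ and $r=\rho^k$ with $1\le n\le k$. Let $D$ be the
disc, and assume that it meets $U$, the other case being trivial. Let $w$ be the
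longest word with $|w|\le n-1$ such that $f_w(U)$ meets $D$. Then
$D\subset f_w(U^+)$. If $|w|<n-1$, then $\Gamma\cap D\subset f_w(\gamma)$ by
\eqref{selfaffine}, and $O(R/r)$ discs suffice.

If $|w|=n-1$, then $\Gamma\cap D$ is covered by the sets
$f_{wv}(\gamma\cap U^+)$ with $|wv|<k$ and the sets $f_{wv}(U)$ with $|wv|=k$.
When $|v|=l$, each of them lies within distance $O(r)$ of $O(1)$ segments of
length $O(\lambda^{n+l})$. Its part in $D$ can thus be covered by
$O(\min\{R,\lambda^{n+l}\}/r)$ discs of radius $r$. By \eqref{count}, the words
of length $l$ need $O(\bar K^lR/r)$ discs in all. The sum over $l\le k-n+1$ is
$O(\bar K^{k-n}R/r)=O((R/r)^{s_0})$.

\smallskip
(b) We may assume that $z\in U^+$. It suffices to find, for each $k$, a point
$z'\in\Gamma$ with $|z'-z|=O(\rho^k)$ and $\kappa(z')=\Omega(\rho^k)$. Let
$\gamma^*=(\gamma\cap U^+)\setminus\bigcup_af_a(U^+)$, and let $w$ be the longest
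word with $|w|\le k$ and $z\in f_w(U^+)$. If $|w|<k$, then $z=f_w(z_0)$ with
$z_0\in\gamma^*$. If $|w|=k$, then by (P4) some point $z_0$ on a non-vertical
edge of $\gamma$ has the same first coordinate as $f_w^{-1}(z)$. By (P2),
$z_0\in\gamma^*$, and $|z-f_w(z_0)|\le3\rho^k$.

There is $c_0>0$, independent of $z_0\in\gamma^*$, such that in $D(z_0,c_0)$ the
curve $\Gamma$ coincides with $\gamma$, and with either a line or the union of
two half-lines along consecutive edges of $\gamma$. By \eqref{selfaffine}, in
$D(f_w(z_0),c_0\rho^k/3)$ the curve $\Gamma$ is the image of this figure under
$f_w$. The maps \eqref{composition} preserve the vertical direction, preserve
left and right, and send the non-vertical edges of $\gamma$ to segments with
uniformly bounded slopes. As $\gamma$ has no sharp vertices, the angle between
the two image half-lines is $\Omega(1)$. Moving from $f_w(z_0)$ a distance
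$c_0\rho^k/6$ along its half-line, away from the vertex, gives the point $z'$.

\smallskip
(c) Given $p=(x,y)\in\Sigma$, choose $j=j(p)$ with $|j|\le M$ and
$|y/x-j\mu|\le\mu/2$. For any $i$, the point $(x',y')=f_{(i,j)}^{-1}(p)$
satisfies
\[
x'\ge x/\lambda\quad\text{and}\quad|y'|\le(\mu x/2+2)/\rho\le x/\lambda,
\]
so it belongs to $\Sigma$ again. Given a sequence $\mathbf i=(i_1,i_2,\dots)$,
define recursively $p_0=p$, $a_k=(i_k,j(p_{k-1}))$ and
$p_k=f_{a_k}^{-1}(p_{k-1})$. Let $z(\mathbf i)\in F$ be the point common to the
sets $f_w(U)$, $w=a_1\dots a_k$. For each of these words, the convex set $f_w(B)$
contains both $z(\mathbf i)$ and $p$. By \eqref{selfaffine},
$[z(\mathbf i),p]\cap\Gamma=\{z(\mathbf i)\}$.

For a slope $|\theta|\le1$ we proceed in the same way. We choose $j$ with
$|\theta-j\mu|\le\mu/2$ and observe that $f_{(i,j)}^{-1}$ takes this slope to
$(\theta-j\mu)/\mu\in[-1,1]$. The ray $R_\theta(z(\mathbf i))$ then lies in all
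the sets $f_w(B)$, so $z(\mathbf i)\in V^\theta(\Gamma)$.

In both cases let $\nu$ be the law of $z(\mathbf i)$ when the $i_k$ are
independent and uniformly distributed. A disc $D$ of radius $r=\rho^{k+1}$ meets
at most one set $f_w(U)$ with $|w|=k$. Choose $l\ge0$ with
$\lambda^{k+l+1}<r\le\lambda^{k+l}$. By \eqref{count}, the condition
$z(\mathbf i)\in D$ allows only $O(K^l)$ values of $(i_1,\dots,i_{k+l})$.
Therefore
\[
\nu(D)=O\bigl(K^l(K\Lambda)^{-k-l}\bigr)=O(K^{-k}r)=O(r^{t_0}).
\]
The mass distribution principle completes the proof.
\end{proof}

The last lemma makes a curve regular by changing only its flat pieces.

\begin{lemma}\label{koch}
Let $\Gamma$ be a Jordan curve that bounds the compact region $\mathcal D$ and
satisfies (a) and (b) of Lemma~\ref{iteration} with some $s_0\ge1$. If
$s_0<s<2$, there is an Ahlfors $s$-regular Jordan curve
$\Gamma'\subset\mathcal D$ that contains $\{z\in\Gamma:\kappa(z)=0\}$.
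\end{lemma}

\begin{proof}
The set $\{\kappa>0\}$ is a countable union of maximal open segments. Divide each
of them into the maximal closed dyadic subsegments $J$ with
$100|J|\le\min_J\kappa$. By maximality and the Lipschitz property,
\begin{equation}\label{whitney}
100|J|\le\kappa(z)\le202|J|\quad\text{for }z\in J .
\end{equation}
For $z\in J$, the set $\mathcal D\cap D(z,100|J|)$ is a half-disc. Let
$\Delta_J\subset\mathcal D$ be the isosceles triangle with base $J$ and legs of
length $2^{-1/s}|J|$. Let $C_J\subset\Delta_J$ be the von Koch arc generated by
two similarities of ratio $2^{-1/s}$ that take $J$ to the two legs. It is a
simple $s$-regular arc with the same endpoints as $J$.

If $|J'|\le|J|$ and $\Delta_{J'}$ meets $\Delta_J$, then by \eqref{whitney} both
bases lie on one diameter of a disc as above. So the triangles share only a
vertex. Also $\Delta_J$ contains no zero of $\kappa$. Replacing each $J$ by $C_J$
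therefore defines a continuous injection of $\Gamma$ that fixes $\{\kappa=0\}$.
Its image is $\Gamma'$.

Let $\nu=\sum_J\HH^s|_{C_J}$, so that $\nu(C_J)$ is comparable to $|J|^s$. Fix
$z\in\Gamma'$ and a small $r>0$. By \eqref{whitney}, the midpoints of distinct
segments $J,J'$ are at least $|J|/2$ apart, and the segments with $|J|\ge r$
whose arcs meet $D(z,r)$ have comparable lengths. So there are $O(1)$ such arcs,
and each contributes $O(r^s)$ to $\nu(D(z,r))$. By (a), the number of arcs that
meet $D(z,r)$ and have $2^{-l-1}r\le|J|<2^{-l}r$ is $O(2^{ls_0})$. Since $s>s_0$,
summing over $l\ge0$ gives $\nu(D(z,r))=O(r^s)$.

If $z\in C_J$ with $|J|\ge r/10$, the bound $\nu(D(z,r))=\Omega(r^s)$ follows
from the regularity of $C_J$. Otherwise the preimage $z_0\in\Gamma$ of $z$
satisfies $|z-z_0|\le r/10$ and $\kappa(z_0)\le21r$. By (b) there is
$z'\in\Gamma\cap D(z_0,r/2)$ with $\kappa(z')=\Omega(r)$, and
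$\kappa(z')\le22r$. A segment $J'$ containing $z'$ has length $\Omega(r)$ and at
most $r/4$. Hence $C_{J'}\subset D(z,r)$, and again $\nu(D(z,r))=\Omega(r^s)$.
\end{proof}

\section{Visible parts from lines}\label{lines}

We prove the upper bounds for closed sets which may be unbounded, since they will
be needed in this form in Section~\ref{points}.

\begin{proposition}\label{connected}
Let $E$ be a closed set with the sector property and $\dimh E\le s$. If $t>1$,
$0<\alpha\le1$ and $t+\alpha(t-1)>s$, then $\HH^t(V^\theta(E))=0$ for
$\HH^\alpha$-almost all $\theta\in[-1,1]$.
\end{proposition}

\begin{proof}
It is enough to consider $V^\theta(E)\cap Q_0$ for a unit square $Q_0$. Choose
$\eps\in(0,1)$ so small that $t-1-2\eps>0$ and $t+\alpha(t-1-2\eps)\ge s+\eps$.
At each dyadic scale $\delta<1$ we define enclosed points using
$\varphi=\delta^{t-1-2\eps}$. By Lemma~\ref{covering}, the points of
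$V^\theta(E)\cap Q_0$ that are not enclosed at scale $\delta$ can be covered by
$O(\delta^{-t+\eps})$ squares of side $\delta$. So, for every $\theta$, the
points that fail to be enclosed at infinitely many scales form an $\HH^t$-null
set.

Since $\dimh E\le s$, there are dyadic squares $Q_i$ with sides $\delta_i<1$ such
that $\sum_i\delta_i^{s+\eps}<\infty$ and every point of $E\cap Q_0$ lies in
infinitely many of them. By Lemma~\ref{angles}, the slopes for which $Q_i$
contains a point enclosed at scale $\delta_i$ lie in a union $\Theta_i$ of $O(1)$
intervals of length $5\delta_i^{t-1-2\eps}$. Put
\[
\Phi(\theta)=\sum_i\delta_i^t\,\mathbf 1_{\Theta_i}(\theta).
\]
A point of $V^\theta(E)\cap Q_0$ that is enclosed at all small scales lies in
infinitely many squares $Q_i$ with $\theta\in\Theta_i$. Hence
$\HH^t(V^\theta(E)\cap Q_0)=0$ whenever $\Phi(\theta)<\infty$.

If a measure $\omega$ satisfies $\omega(I)\le|I|^\alpha$ for all intervals $I$,
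then
\[
\int\Phi\,d\omega=O\Bigl(\sum_i\delta_i^{t+\alpha(t-1-2\eps)}\Bigr)<\infty .
\]
By Frostman's lemma \cite[Theorem 8.8]{M1}, the Borel set $\{\Phi=\infty\}$ is
$\HH^\alpha$-null.
\end{proof}

A closed set $E$ is \textbf{locally $s$-regular} if it carries a Radon measure
$\nu$ for which \eqref{regular} holds on each bounded subset of $E$, with a
constant depending on the subset.

\begin{proposition}\label{ahlfors}
If $E$ is locally $s$-regular and $1<s\le2$, then
$\dimh V^\theta(E)\le\frac{s+1}2$ for almost all $\theta\in[-1,1]$.
\end{proposition}

\begin{proof}
Fix a unit square $Q_0$ and restrict $\nu$ to its $1$-neighbourhood. Implicit
constants may depend on this measure. Let $\psi\ge0$ be a smooth compactly
supported function that equals $1$ on $[-5,5]$. For a half-open dyadic square
$Q$, put
\[
F_{Q,n}(v)=2^n\int_Q\psi\bigl(2^n(v-\pi_\theta(z))\bigr)\,d\nu(z),\qquad
G_{Q,n}=F_{Q,n+1}-F_{Q,n}.
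\]
For a dyadic interval $I$ of length $2^{-n}$, let $H_n(I)$ be the maximum of
$\sup_I|G_{Q,n}|$ over the dyadic squares $Q$ with side between $2^{-n}$ and $1$.
All these quantities depend on $\theta$.

\smallskip
\noindent\textbf{Claim 1.} For almost all $\theta$, we have
$\sum_IH_n(I)\le n^22^{n(3-s)/2}$ for all large $n$.
\smallskip

Let $\nu_Q=\nu|_Q$. The upper bound in \eqref{regular} gives, for all $R>0$,
\[
\int_{|\eta|\le R}|\widehat{\nu_Q}(\eta)|^2\,d\eta
=O\Bigl(R^2\iint\frac{d\nu_Q(z)\,d\nu_Q(z')}{(1+R|z-z'|)^3}\Bigr)
=O\bigl(R^{2-s}\nu(Q)\bigr).
\]
The function $G_{Q,n}$ is the convolution of the projection of $\nu_Q$ under
$\pi_\theta$ with $2^n\chi(2^n\cdot)$, where $\chi=2\psi(2\,\cdot)-\psi$ has mean
zero. Plancherel's theorem and the substitution $\eta=(-\theta\xi,\xi)$ yield
\begin{multline*}
\int_{-1}^1\int\bigl(|G_{Q,n}|^2+4^{-n}|G_{Q,n}'|^2\bigr)\,dv\,d\theta\\
=O\Bigl(\int|\widehat{\nu_Q}(\eta)|^2
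\min\Bigl\{\frac{|\eta|}{2^n},\frac{2^n}{|\eta|}\Bigr\}^2\frac{d\eta}{|\eta|}\Bigr)
=O\bigl(2^{n(1-s)}\nu(Q)\bigr).
\end{multline*}
Next we use $\sup_I|G|^2=O\bigl(2^n\int_I(|G|^2+4^{-n}|G'|^2)\bigr)$ and sum over
$I$ and over the $n+1$ generations of squares. For $n\ge1$ this gives
\[
\int_{-1}^1\sum_IH_n(I)^2\,d\theta=O(n2^{n(2-s)}).
\]
Only $O(2^n)$ terms of the sum are non-zero. By the Cauchy--Schwarz inequality,
$\int\sum_IH_n(I)\,d\theta=O(n^{1/2}2^{n(3-s)/2})$. Markov's inequality and the
Borel--Cantelli lemma prove the claim.

Fix $\theta$ as in Claim 1. Cut each strip $\pi_\theta^{-1}(I)$, $|I|=2^{-n}$,
into cells by the lines $x\in2^{-n}\Z$. In each strip, number the cells that meet
$E\cap Q_0$ from right to left. For $z\in V^\theta(E)\cap Q_0$, let $r_n(z)$ be
the number given to the cell containing $z$. Write $v=\pi_\theta(z)$ and
$h_n=H_n(I)$, where $I$ is the dyadic interval of length $2^{-n}$ containing $v$.

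\smallskip
\noindent\textbf{Claim 2.} We have $r_n(z)=O(1+n^32^{n(s-1)}h_n)$ for infinitely
many $n$, with a constant independent of $z$.
\smallskip

In each of the first $r_n(z)$ cells choose a point of $E\cap Q_0$, and take the
disc of radius $2^{-n}$ around it. These discs have bounded overlap. Each has
measure $\Omega(2^{-ns})$ and projects into $[v-5\cdot2^{-n},v+5\cdot2^{-n}]$.
They are covered by $O(1)$ unit dyadic squares $Q$, for which
$F_{Q,n}=F_{Q,0}+\sum_{k<n}G_{Q,k}$. Hence
\begin{equation}\label{head}
r_n(z)=O\Bigl(2^{n(s-1)}\Bigl(1+\sum_{k<n}h_k\Bigr)\Bigr).
\end{equation}

All but $O(1)$ of the discs can also be covered by $O(n)$ dyadic squares $Q$,
with sides between $2^{-n}$ and $1$, whose closures lie in $\{x>x(z)\}$. Indeed,
for $0\le j<n$ we use $O(1)$ squares of side $2^{j-n}$ to cover the points of the
discs with $x-x(z)\in[2^{j+1-n},2^{j+2-n}]$. Since $z$ is visible, the compact
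set $E\cap\overline Q$ misses the line $\pi_\theta=v$. Thus $F_{Q,k}(v)=0$ for
large $k$, and $F_{Q,n}(v)=-\sum_{k\ge n}G_{Q,k}(v)$. This gives
\begin{equation}\label{tail}
r_n(z)=O\Bigl(1+n2^{n(s-1)}\sum_{k\ge n}h_k\Bigr).
\end{equation}

If $\sum_kh_k=\infty$, then $1+\sum_{k<n}h_k\le n^2h_n$ for infinitely many $n$.
Otherwise the left-hand side would eventually grow by a factor of at most
$1+n^{-2}$ at each step, and would stay bounded. If $\sum_kh_k<\infty$, then
$\sum_{k\ge n}h_k\le n^2h_n$ for infinitely many $n$. Otherwise the tails would be
positive and would eventually retain a proportion of at least $1-n^{-2}$ at each
step, and would not tend to zero. So Claim 2 follows from \eqref{head} or
\eqref{tail}.

In the strip over $I$, keep the cells whose number is at most
$C(1+n^32^{n(s-1)}H_n(I))$, where $C$ is the constant in Claim 2. By Claim 1 we
keep $O(n^52^{n(s+1)/2})$ cells of diameter $O(2^{-n})$ in all. By Claim 2, every
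point of $V^\theta(E)\cap Q_0$ lies in such a cell for infinitely many $n$. Hence
this set has dimension at most $\frac{s+1}2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{upper} for lines]
We may assume that $s>1$. A line $\ell$ disjoint from $E$ splits $E$ into two
relatively open and closed parts, one of which may be empty. A compact set has
only countably many such subsets. Moreover, $V_\ell(E)$ is the union of the
visible parts of the two pieces in the two directions normal to $\ell$. After a
rotation by a multiple of $\frac\pi2$, each of these has the form
$V^\theta(E')$ with $|\theta|\le1$, where $E'$ is the rotated piece.

If $E$ is regular, we apply Proposition~\ref{ahlfors} to these countably many
sets. If $E$ is connected, we apply Proposition~\ref{connected}, first with
$\alpha=1$ and $t$ decreasing to $\frac{s+1}2$, and then with $t$ fixed and
$\alpha$ decreasing to $\frac{s-t}{t-1}$.
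\end{proof}

\begin{proof}[Proof of Theorem~\ref{sharp} for lines]
Let $s'=\min\{s,\frac65\}$. For $M$ as in Lemma~\ref{pattern}, take
\[
\Lambda=\bigl\lceil10^4M^{\frac2{s'-1}-1}\bigr\rceil\ge10^4M^9 .
\]
Then $1/\rho\ge M^{2/(s'-1)}$, and the two sides are comparable. For large $M$ we
have $\bar K<M^2$, while $\log K/\log M\to1$. By \eqref{exponents},
\begin{equation}\label{limit}
s_0<s'\quad\text{and}\quad t_0\to\frac{s'+1}2\quad\text{as }M\to\infty .
\end{equation}

Take a regular octagon inscribed in the unit circle. To \textbf{insert} a curve
$\Gamma_0$ in one of its sides, choose a similarity $\phi$ that takes the
$y$-axis to the line of that side and the positive $x$-direction to the outer
normal. Then replace $\phi(\{0\}\times[-1,1])$ by $\phi(\Gamma_0\cap U)$. We
require the ratio of $\phi$ to be less than $1/(8M)$, and the rectangle
$\phi([-2,0]\times[-6,6])$ to lie within distance $\frac1{100}$ of the midpoint of
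the side. If several curves are inserted, these rectangles are to be disjoint.

The resulting curve lies in the closed octagon, and it agrees with
$\phi(\Gamma_0)$ in $\phi(B)$. A ray that starts in $U$ with slope in $[-1,1]$
stays in $B$. So by Lemma~\ref{iteration}(c), in each direction within
$\frac\pi4$ of the outer normal, a subset of $\phi(F)$ of dimension at least
$t_0$ is visible. If we insert $\Gamma_0$ in all eight sides, this covers all
directions, and hence all lines disjoint from the curve.

For (i), insert in each side a sequence of curves with $M\to\infty$, accumulating
only at the midpoint. We obtain a Jordan curve $\Gamma$. By \eqref{limit}, all
the sets $V_\ell(\Gamma)$ have dimension at least $\frac{s+1}2$. We have
$\dimh\Gamma\le s$ by Lemma~\ref{iteration}(a), and then $\dimh\Gamma=s$ by
Theorem~\ref{upper}.

For (ii), fix $M$ with $t_0\ge t$ and insert one copy of $\Gamma_0$ in each side.
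The Jordan curve obtained satisfies (a) and (b) of Lemma~\ref{iteration}. Let
$\Gamma'$ be the $s$-regular curve given by Lemma~\ref{koch}. It contains the
sets $\phi(F)$. The lines of sight found above are connected, miss the old curve
except at their initial points, and leave the octagon. They therefore lie outside
the region $\mathcal D$ bounded by the old curve, and so they miss $\Gamma'$ as
well. Thus $\Gamma'$ is the required curve.
\end{proof}

\section{Visible parts from points}\label{points}

The upper bounds are transferred to points by a projective transformation.

\begin{proof}[Proof of Theorem~\ref{upper} for points]
Assume that $s>1$. Let $J$ be a closed segment disjoint from $E$. We first prove
the bound for $\HH^1$-almost all $p\in J$. After a similarity,
$J=\{0\}\times[-1,1]$. The part of $E$ on the $y$-axis has dimension at most $1$,
so by symmetry it is enough to consider $V_p(E)\cap\{x>0\}$.

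The map $\Psi(x,y)=(1/x,y/x)$ is a locally bi-Lipschitz involution of the
half-plane $\{x>0\}$. It takes the open segment from $z$ to $(0,\theta)$ onto the
ray $R_\theta(\Psi(z))$. The set $E'=\Psi(E\cap\{x>0\})$ is closed in $\R^2$, and
\[
V_{(0,\theta)}(E)\cap\{x>0\}=\Psi(V^\theta(E'))\quad\text{for }|\theta|\le1 .
\]

If $E$ is regular, then $E'$ is locally regular and Proposition~\ref{ahlfors}
applies. If $E$ is connected, then $E'$ has the sector property. Indeed, $\Psi$
takes a sector as in the definition of that property to an open triangle with
base in $J$. The boundary of this triangle is disjoint from $E$, and the point
$\Psi(a)\in E$ is outside it, so the triangle is disjoint from $E$. Thus
Proposition~\ref{connected} applies.

The theorem follows from Fubini's theorem once we know that
$\{p\notin E:\dimh V_p(E)>t\}$ is measurable for each $t$. The set
$\{(p,z):p\notin E,\ z\in V_p(E)\}$ is Borel. By Frostman's lemma,
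$\dimh V_p(E)>t$ if and only if some probability measure $\nu$ on $E$ gives full
mass to $V_p(E)$ and satisfies $\nu(D(z,r))\le nr^{t+1/n}$ for some integer
$n\ge1$ and all discs. This is a Borel condition on the pair $(p,\nu)$. Hence the
set in question is analytic, and therefore measurable.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sharp} for points]
We use the curves constructed in Section~\ref{lines}. Given $p$ with $|p|\ge2$,
choose a side of the octagon whose outer normal makes an angle of at most
$\frac\pi8$ with $p$. Let $\phi$ be a similarity used in this side. The vector
$p-\phi(0)$ has normal component at least
$(|p|-1)\cos\frac\pi8\ge0.46|p|$, and tangential component at most
$|p|\sin\frac\pi8+\frac1{100}\le0.39|p|$ in absolute value. Since the ratio of
$\phi$ is less than $1/(8M)$, we have $\phi^{-1}(p)\in\Sigma$.

By Lemma~\ref{iteration}(c), a subset of $\phi(F)$ of dimension at least $t_0$ is
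visible from $p$ along segments in $\phi(B)$. As in the case of lines, these
segments are not obstructed by the rest of the curve or by the von Koch arcs. The
conclusion follows from \eqref{limit}.
\end{proof}

\end{document}
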